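# Finite Presentability of $\mathrm{SL}_3$ over the Ring of Integral Laurent Polynomials

Claude

*Autonomous unpublished manuscript*

## Introduction

The subject of this paper is the group
$$\mathrm{SL}_3(\mathbb Z[t,t^{-1}]).$$
We show that it is finitely presented.

Finite generation and finite presentability are the first two of Wall's finiteness properties $F_m$. For polynomials over a finite field these properties are understood. If $\mathbf G$ is a Chevalley group of rank $n$, then $\mathbf G(\mathbb F_q[t])$ is of type $F_{n-1}$ but not $F_n$, while $\mathbf G(\mathbb F_q[t,t^{-1}])$ is of type $F_{2n-1}$ but not $F_{2n}$. This is the main result of Witzel's thesis [Wit11]. It builds on work of Nagao, Stuhler, Behr, Abels and Abramenko, and is a case of the Rank Theorem of Bux, Köhl and Witzel [BKW13]. Thus inverting $t$ improves the finiteness properties. For instance, $\mathrm{SL}_3(\mathbb F_q[t])$ is not finitely presented, but $\mathrm{SL}_3(\mathbb F_q[t,t^{-1}])$ is.

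When $\mathbb F_q$ is replaced by $\mathbb Z$, the rings have Krull dimension two and the buildings are no longer locally finite. Negative results have been carried over to this setting. Krstić and McCool [KM97, KM99] showed that $\mathrm{SL}_2(\mathbb Z[t,t^{-1}])$ and $\mathrm{SL}_3(\mathbb Z[t])$ are not finitely presented. Geometric proofs and extensions are due to Bux and Wortman [BW06] and to Bux, Mohammadi and Wortman [BMW10].

The positive results have come from algebraic $K$-theory. Suslin [Sus77] proved that $\mathrm{SL}_n(\mathbb Z[t])$ and $\mathrm{SL}_n(\mathbb Z[t,t^{-1}])$ are generated by elementary matrices for $n\ge3$. Both are finitely presented for $n\ge5$, by the work of Rehmann and Soulé [RS76] together with stability for $K_2$ [vdK76]; see [Bha26] for recent stability results over Laurent polynomial rings. The stability argument treats the two rings alike, so it cannot reach $n=3$. Allcock [All16] proved that the affine Steinberg group of type $\tilde A_2$ over $\mathbb Z$ is finitely presented. This leaves the problem of controlling the kernel $K_2(3,\mathbb Z[t,t^{-1}])$ of its map to the matrix group.

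We show that inverting $t$ makes $\mathrm{SL}_3$ finitely presented over $\mathbb Z$ as well. Let $e_{ij}$ be the elementary matrix with entry $1$ in position $(i,j)$. Let $d_i$ be the diagonal matrix with $i$-th entry $t$ and other entries $1$.

**Main Theorem.** *The group $\mathrm{GL}_3(\mathbb Z[t,t^{-1}])$ is the quotient of the free product of $\mathrm{GL}_3(\mathbb Z)$ and the free abelian group on $d_1,d_2,d_3$ by the relations*
$$\pi d_i\pi^{-1}=d_{\pi(i)},\qquad [d_3,e_{12}]=1,\qquad [d_1d_2,e_{12}]=1,$$
*where $\pi$ ranges over the signed permutation matrices. In particular, $\mathrm{GL}_3(\mathbb Z[t,t^{-1}])$ and $\mathrm{SL}_3(\mathbb Z[t,t^{-1}])$ are finitely presented.*

**Corollary.** *The group $K_2(3,\mathbb Z[t,t^{-1}])$ is central in $\mathrm{St}_3(\mathbb Z[t,t^{-1}])$. It is generated by the symbols $\{-1,-1\}$ and $\{t,-1\}$, and maps isomorphically onto the stable group $K_2(\mathbb Z[t,t^{-1}])\cong(\mathbb Z/2)^2$.*

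The full analogue of Witzel's theorem would say that $\mathrm{SL}_3(\mathbb Z[t,t^{-1}])$ is of type $F_3$ but not $F_4$. We do not decide this.

As in [Wit11], the proof takes place in a twin building, here that of $\mathrm{SL}_3(\mathbb Q[t,t^{-1}])$. A pair of opposite vertices defines a vector bundle $E$ on $\mathbb P^1_{\mathbb Z}$ that is trivial over $\mathbb Q$. Our Morse function is the order of the finite group $H^1(E(-1))$. Its variation is governed by two lattices of equal covolume, the fibres of $E$ at $0$ and $\infty$. Minkowski's theorem provides descending directions, much as in the modular symbol algorithm of Ash and Rudolph [AR79]. Some arithmetic input of this kind is necessary: $\mathrm{SL}_3(\mathbb F_q[s][t,t^{-1}])$ retracts onto $\mathrm{SL}_3(\mathbb F_q[s])$ and is not finitely presented.

Minkowski's theorem is needed at its critical constant, and the critical lattices produce cells of constant height. The idea of treating such cells by a secondary height function is taken from [BW11] and [Wit11], although our secondary height is a different one.

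Section 1 collects preliminaries. The height is introduced in Section 2, and the cells of constant height are studied in Sections 3 and 4. Section 5 contains the Morse-theoretic step, which we phrase as the extension of a covering from one sublevel set to the next. The Main Theorem is proved in Section 6.

## 1. Basic Definitions and Properties

Throughout, $R=\mathbb Z[t,t^{-1}]$ and $L=\mathbb Q[t,t^{-1}]$. Angle brackets denote $\mathbb Q$-spans. We often use the same letter for a vector and the line it spans.

### Pairs of Lattices

Let $\Lambda^+$ and $\Lambda^-$ be lattices in a $\mathbb Q$-vector space $V$, both of covolume $1$. The *determinant* $\det(U,W)$ of a decomposition $V=U\oplus W$ is the covolume of $(\Lambda^+\cap U)\oplus(\Lambda^-\cap W)$. The pair $(U,W)$ is *small* if $\det(U,W)<1$.

The following is due to Minkowski for $n\le3$, which is all we need, and to Hajós in general [Haj42].

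**Fact 1.1.** *Let $v_1,\dots,v_n$ be a basis of $\Lambda^+$. Either $\Lambda^-$ contains a non-zero vector whose coordinates all have absolute value less than $1$, or, after reordering the $v_i$, it has a basis $b_1,\dots,b_n$ with $b_j\in v_j+\langle v_{j+1},\dots,v_n\rangle$.*

The vertices of the *Farey graph* of a lattice of rank two are the lines. Two lines are adjacent if they are spanned by a basis of the lattice. This graph is connected, and the neighbours of any vertex span a connected subgraph. Hence:

**Observation 1.2.** *The Farey graph stays connected if a set of pairwise non-adjacent vertices is removed.* ∎

Let $\dim V=2$. A line $y$ is *neutral* if $\Lambda^+\cap y=\Lambda^-\cap y$. A small pair contains no neutral line. If two neutral lines have determinant $1$, then $\Lambda^+=\Lambda^-$.

**Lemma 1.3.** *If $\dim V=2$ and $\Lambda^+\ne\Lambda^-$, then any two non-neutral lines are joined by a sequence of lines in which consecutive members form a small pair in some order.*

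*Proof.* By Observation 1.2 it suffices to treat non-neutral lines spanned by a basis $v_1,v_2$ of $\Lambda^+$. The second alternative of Fact 1.1 would make one of them neutral. So there is a vector $w$ as in the first alternative. Each $v_i$ either spans the same line as $w$ or forms a small pair with it. ∎

### Forms and Alcoves

Let $M$ be a projective $R$-module of rank $n\in\{2,3\}$ and put $M_{\mathbb Q}=M\otimes\mathbb Q$. A *form* is the $\mathbb Q$-span $V$ of an $L$-basis of $M_{\mathbb Q}$. A *cusp* is a proper non-zero direct summand of the $L$-module $M_{\mathbb Q}$. We identify a proper non-zero subspace of $V$ with the cusp it spans, and say that $V$ *contains* this cusp.

A *move* replaces a form $V=U\oplus W$ by $U\oplus tW$, where $U,W\ne0$. We say that it is a move *along* $U$, and also along $W$. The forms $V$ and $tV$ are identified, except in calculations with representatives. With this convention moves are reversible.

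A form is recovered from $P^+=V[t]$ and $P^-=V[t^{-1}]$ as $V=P^+\cap P^-$. A form $V'$ arises from $V$ by a move exactly when
$$tP^+\subsetneq P'^+\subsetneq P^+\quad\text{and}\quad P^-\subsetneq P'^-\subsetneq tP^-. \tag{1.1}$$

A *frame* is the set of rank one cusps given by an $L$-basis $v_1,\dots,v_n$. The cusps spanned by subsets of the basis are its *faces*. For $\omega\in\mathbb R^n$ give $t^kv_i$ the *weight* $\omega_i+k$. The *alcoves* of the frame are the components of the set of those $\omega$ for which all weights are distinct.

Given an alcove, list the vectors $t^kv_i$ by decreasing weight. This gives a sequence $(u_j)_{j\in\mathbb Z}$ with $u_{j-n}=tu_j$. We denote the alcove by any $n$ consecutive terms, so that
$$(u_1,\dots,u_n)=(tu_n,u_1,\dots,u_{n-1}).$$
The forms spanned by $n$ consecutive terms are the $n$ *vertices* of the alcove.

Now let $n=3$. Three forms are the vertices of an alcove exactly when, suitably ordered and scaled, they satisfy (1.1) in pairs. Indeed, this condition describes two opposite flags in the first form. Let $X$ be the $2$-complex whose vertices, edges and triangles are the forms, moves and alcoves. It is the complex of pairs of opposite cells in the twin building of $\mathrm{SL}_3(L)$. That group acts on $X$ with an alcove as strict fundamental domain. By the Curtis–Tits theorem of Abramenko and Mühlherr [AM97], it is the amalgam of the three vertex stabilizers along their intersections. Equivalently:

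**Fact 1.4.** *The complex $X$ is simply connected.*

A *chamber* is a flag of two cusps. Two chambers are *adjacent* if they share a cusp. The lines and planes of a form $V$ are the vertices of a graph $\Delta(V)$, whose edges are the chambers of $V$. A frame in $V$ gives a *hexagon* in $\Delta(V)$.

If $V=U\oplus z$ with $U$ a plane, then each line $y\subset U$ defines a path
$$\gamma_y=(U,\ y,\ y+z,\ z).$$
The chambers common to $V$ and $U\oplus tz$ are those on these paths. The hexagon of the frame $\{y,y',z\}$ is $\gamma_y\cup\gamma_{y'}$.

**Observation 1.5.** *Let $\{v_1,v_2,v_3\}$ be a frame and $w$ a line in $V$. Consider the frames obtained by replacing one $v_i$ by $w$. The original hexagon lies in the union of their hexagons, and is null-homotopic once these are filled in.* ∎

### Steinberg Relations

The following device is well known from presentations of Kac–Moody groups, compare [All16].

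**Lemma 1.6.** *Let $\mathbf P\le\mathrm{GL}_3$ be a standard parabolic subgroup. Let a group be generated by a homomorphic image of $\mathbf P(\mathbb Z)$ and commuting elements $d_1,d_2,d_3$. Assume that $d_1d_2d_3$ is central, and that $d_k$ commutes with $e_{ij}\in\mathbf P(\mathbb Z)$ whenever $\{i,j,k\}=\{1,2,3\}$. Put $x_{ij}(at^m)=d_i^me_{ij}^ad_i^{-m}$.*

*Then these elements satisfy the Steinberg commutator relations for any two distinct, non-opposite roots of $\mathbf P$. If $e_{ik},e_{kj}\in\mathbf P(\mathbb Z)$, then the $x_{ij}(at^m)$ commute with each other.*

*Proof.* The $d_k$ conjugate the $x_{ij}(at^m)$ as the corresponding matrices do. Two independent roots of $A_2$ form a basis of the root lattice. So each relation of the first kind is conjugate to one in $\mathbf P(\mathbb Z)$. For the last claim, $x_{ij}(at^m)$ is the commutator of $x_{ik}(at^m)$ and $x_{kj}(1)$, and both commute with every $x_{ij}(bt^l)$. ∎

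## 2. Height

In this section we define the Morse function and compare it with the corresponding function in rank two.

Let $V$ be a form. The modules $M^\pm=M\cap P^\pm$ are finitely generated and reflexive over $\mathbb Z[t]$ and $\mathbb Z[t^{-1}]$ respectively, hence projective. They glue to a vector bundle $E=E_V$ on $\mathbb P^1_{\mathbb Z}$. This bundle is trivial over $\mathbb Q$, and $H^0(E)=M\cap V$.

The fibres of $E$ along the sections $0$ and $\infty$ are the lattices $\Lambda^\pm=\Lambda^\pm(V)\subset V$ of constant terms of elements of $M^\pm$. Since $\det E$ is trivial, they have the same covolume, which we normalize to be $1$. The *height* of $V$ is
$$h(V)=|H^1(E(-1))|=\bigl|M/(M^++t^{-1}M^-)\bigr|.$$

By Serre duality, the dual form $V^*$ for the module $M^*$ has the same height. Duality preserves moves and alcoves, and for $n=3$ it interchanges lines and planes. We use it freely.

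**Observation 2.1.** *The following are equivalent: $h(V)=1$; the form $V$ is spanned by an $R$-basis of $M$; $\Lambda^+\subseteq M$; $\Lambda^-\subseteq M$.*

*Proof.* Each condition says that $E$ is trivial. If $h(V)=1$, then $E$ is trivial on every fibre over $\operatorname{Spec}\mathbb Z$, hence trivial. If $\Lambda^\pm\subseteq M$, then a basis of that lattice consists of sections whose wedge product generates $\det E$. ∎

**Lemma 2.2.** *If $V=U\oplus W$ and $V'=U\oplus tW$, then $h(V')=\det(U,W)\,h(V)$.*

*Proof.* The module $M^+(V')$ consists of the elements of $M^+$ with constant term in $U$. The module $t^{-1}M^-(V')$ consists of the elements of $M^-$ with constant term in $W$. Put
$$D=M/(M^+(V')+t^{-1}M^-).$$
This abelian group is finitely generated, and the $W$-component of the constant term identifies $D\otimes\mathbb Q$ with $W$.

The numbers $h(V)$ and $h(V')$ are the indices of two subgroups of $D$. The first maps isomorphically onto the projection of $\Lambda^+$ to $W$ along $U$, the second onto $\Lambda^-\cap W$. The ratio of these covolumes is $\det(U,W)$. ∎

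Let $U\subset V$ be a proper subspace of dimension $r\ge1$, and let $s_U$ generate $\bigwedge^rU\cap\bigwedge^rM$. As a section of $\bigwedge^rE$, it has no zero over $\mathbb Q$ and does not vanish identically on any fibre. So its zero scheme $Z_U$ is finite. Write $|Z_U|$ for the order of its coordinate ring, and $\nu(U)$ for the order of the part away from the sections $0$ and $\infty$. Thus $\nu(U)$ is the index in $R$ of the ideal of values of linear forms on $s_U$. It depends only on the cusp.

We call $U$ *clean* in $V$ if $|Z_U|=\nu(U)$. This means that $s_U$ is primitive in both $\bigwedge^r\Lambda^+$ and $\bigwedge^r\Lambda^-$.

If $n=3$, a plane $U$ is itself a form for the module $M\cap LU$. We call it the *panel* of $V$ at $U$. Dually, the panel at a line $x$ is the form $x^\perp\subset V^*$. The lines of a panel correspond to the chambers of $V$ through the given cusp.

**Lemma 2.3.** *If $n=2$, then $h(V)=|Z_x|$ for every line $x$. If $n=3$, then $h(V)=h(U)|Z_U|$ for every plane $U$, and $h(V)=h(x^\perp)|Z_x|$ for every line $x$.*

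*Proof.* For a hyperplane $U$, the wedge product with $s_U$ gives an exact sequence $0\to E_U\to E\to\mathcal I_{Z_U}\to0$. Twist by $\mathcal O(-1)$ and take cohomology. The last formula follows by duality. ∎

If a plane $U$ is clean, then $E_U$ is a subbundle along both sections. In that case $\Lambda^\pm(U)=\Lambda^\pm\cap U$, and a line of $U$ is clean in $U$ if and only if it is clean in $V$.

For the rest of this section let $n=3$. Let $\sigma$ be a cusp or a chamber, regarded as a flag. It is *clean* in $V$ if its members are. Let $\operatorname{gr}M$ be the direct sum of the reflexive hulls of the successive quotients of the filtration that $\sigma$ induces on $M$. It carries an obvious flag.

**Lemma 2.4.** *There is a bijection between the forms for $M$ in which $\sigma$ is clean and the forms for $\operatorname{gr}M$ in which the obvious flag is clean. It preserves the forms induced on the graded pieces. It also preserves moves, moves along members of the flag, and alcoves.*

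*Proof.* Put $\widehat M=M\otimes\mathbb Z((t))$. Completion identifies the $\mathbb Q[t]$-lattices $P^+$ with the $\mathbb Q[[t]]$-lattices $\widehat P^+$ in $M\otimes\mathbb Q((t))$, and $\widehat M\cap\widehat P^+=M^+\otimes\mathbb Z[[t]]$. Cleanness along the section $0$ says that $\sigma$ induces a flag of direct summands of this module. So it depends only on $\widehat M$, the flag and $\widehat P^+$.

Each successive quotient has finite index in its reflexive hull. A finite $R$-module is killed by some $1-t^m$, which is a unit of the flat $R$-algebra $\mathbb Z((t))$. So the successive quotients of $\widehat M$ are projective. Hence there is a flag-preserving isomorphism $\widehat M\cong\widehat{\operatorname{gr}M}$ that is the identity on the graded pieces.

Use this isomorphism to transport $P^+$, and an analogous one at $\infty$ to transport $P^-$. The resulting pair again defines a form, because an extension of trivial bundles on $\mathbb P^1_{\mathbb Q}$ is trivial. The remaining assertions follow from (1.1). ∎

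**Corollary 2.5.** *The panel of $V$ at a subspace occurs in a form of smaller height if and only if that subspace is not clean in $V$. A chamber of $V$ lies in a form of smaller height if and only if it is not clean in $V$.*

*Proof.* By Lemma 2.3, the height of a form with panel $U$ is a multiple of $\nu(U)h(U)$, with equality exactly when $U$ is clean. Applying that lemma to $U$ as well gives the same kind of statement for a chamber. Forms attaining the bounds exist by Lemma 2.4, since in $\operatorname{gr}M$ one can take a direct sum of forms. ∎

**Lemma 2.6.** *The forms in which a given cusp is clean and has a given panel are connected by moves along that cusp.*

*Proof.* By duality let the panel be a plane $U\subset V$. If $z$ is a complement of $\Lambda^-\cap U$ in $\Lambda^-$, then $\det(U,z)=1$. So $U\oplus tz$ has the same height and panel as $V$, and $U$ is clean in it. This move replaces $P^+$ by $U[t]+tP^+$.

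Similarly, a complement $z$ in $\Lambda^+$ gives the form $U\oplus t^{-1}z$. This move replaces $P^-$ by $U[t^{-1}]+t^{-1}P^-$. Its effect on $P^+$ depends only on $P^+$ and on the image of $z$ in $P^+/tP^+$.

Given two forms, first use such moves to make them induce the same form on $M_{\mathbb Q}/LU$. After sufficiently many moves of the first kind they have the same $P^+$. Then apply moves of the second kind, making the same choices for both. This keeps the lattices $P^+$ equal and eventually makes the lattices $P^-$ equal. ∎

## 3. Flat Alcoves

We now describe how the height varies within one frame. Again $n\in\{2,3\}$.

Fix an alcove and expand the elements of $M$ in the basis $(u_j)$. Let $a^+(u_j)$ be the least positive coefficient with which $u_j$ occurs as the term of lowest weight in an element of $M$. Define $a^-(u_j)$ in the same way using terms of highest weight. These numbers do not change when $u_j$ is multiplied by $t$.

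For $V=\langle u_1,\dots,u_n\rangle$, the lattices $\Lambda^+$ and $\Lambda^-$ have bases whose $j$-th vectors lie in
$$a^+(u_j)u_j+\langle u_1,\dots,u_{j-1}\rangle\quad\text{and}\quad a^-(u_j)u_j+\langle u_{j+1},\dots,u_n\rangle \tag{3.1}$$
respectively. So Lemma 2.2 gives
$$h(\langle u_1,\dots,u_j,tu_{j+1},\dots,tu_n\rangle)=h(V)\prod_{i>j}\frac{a^-(u_i)}{a^+(u_i)}. \tag{3.2}$$

A *wall* of the alcove is a pair $(v,w)$ of consecutive terms. Put $B=\langle v,w\rangle$. Let $\Lambda_B^+$ consist of the $B$-components of the elements of $M$ that have no term of lower weight than $w$. Let $\Lambda_B^-$ consist of the $B$-components of those that have no term of higher weight than $v$. Replacing $(v,w)$ by another basis of $B$ gives an alcove with the same lattices $\Lambda_B^\pm$, and with the same numbers $a^\pm$ outside $B$ and its translates.

Exchanging $v$ and $w$ *crosses* the wall within the frame. Let $\delta^\pm$ be the index of $(\Lambda_B^\pm\cap v)\oplus(\Lambda_B^\pm\cap w)$ in $\Lambda_B^\pm$. Crossing has the effect
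$$\begin{aligned}a^+(v)&\mapsto a^+(v)/\delta^+, & a^+(w)&\mapsto\delta^+a^+(w),\\ a^-(v)&\mapsto\delta^-a^-(v), & a^-(w)&\mapsto a^-(w)/\delta^-.\end{aligned} \tag{3.3}$$
Together with (3.2) this shows:

**Observation 3.1.** *If $n=2$, the function $k\mapsto\log h(\langle v,t^kw\rangle)$ is convex.* ∎

For a proper non-empty subset $I\subset\{1,\dots,n\}$ put $v_I=\bigwedge_{i\in I}v_i$ and $a_I^\pm=\prod_{i\in I}a^\pm(v_i)$. Let $m_I$ be the least positive rational number with $m_Iv_I\in\bigwedge^{|I|}M$. Let $\mathbf 1_I\in\mathbb R^n$ be the indicator vector of $I$.

**Lemma 3.2.** *The quotients $m_I/a_I^\pm$ are integers. For the alcoves containing $\omega+k\mathbf 1_I$ with $k$ large, one has $a_I^+=m_I$.*

*Proof.* Up to a power of $t$, the vector $m_Iv_I$ lies in $\bigwedge^{|I|}\Lambda^\pm$. By (3.1), $m_I/a_I^\pm$ is one of its coordinates.

Since $\nu$ is finite, there is a linear form $\mu\colon\bigwedge^{|I|}M\to R$ with $\mu(m_Iv_I)=1-t^m$ for some $m\ge1$. The module $\bigwedge^{|I|}M$ contains an element with lowest term $a_I^+v_I$. If $k$ is large, $\mu$ maps all terms of greater weight into $t\mathbb Q[t]$. So the constant term $a_I^+/m_I$ of the image is an integer. ∎

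An alcove is *flat* if all its vertices have the same height, which we call the height of the alcove. By (3.2) this means $a^+=a^-$. We always *normalize* the basis of a flat alcove so that $a^+=a^-=1$. Then $v_1\wedge\dots\wedge v_n$ generates $\det M$. The face belonging to $I$ is *integral* if $v_I\in\bigwedge^{|I|}M$.

**Observation 3.3.** *Consider a flat alcove.*

1. *An integral face is clean in every vertex. A face spanned by an initial or final segment of $(u_1,\dots,u_n)$ is integral if and only if it is clean in $\langle u_1,\dots,u_n\rangle$. In particular, a non-integral face fails to be clean in some vertex.*
2. *If $n=3$ and two planes are integral, so is their intersection.*
3. *If all lines are integral, the height is $1$.*

*Proof.* The first statement follows from (3.1). The second is dual to the fact that two integral lines span an integral plane. The third follows from Observation 2.1. ∎

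Let $(v,w)$ be a wall of a flat alcove of height $N$. The lattices $\Lambda_B^\pm$ have equal covolume, so the terminology of Section 1 applies to $B$. The line $w$ is neutral exactly when $\delta^+=1$, and $v$ is neutral exactly when $\delta^-=1$.

If $(v,w)$ is replaced by another basis $(v',w')$ of $B$, all vertices but one stay the same. By (3.2) the remaining vertex has height $N\det(v',w')$. So a pair of determinant $1$ gives another flat alcove, and a small pair gives a frame that lies in a form of smaller height.

We call the wall *open* if neither $v$ nor $w$ is neutral. At a wall that is not open we allow the following *steps*.

- If both lines are neutral, replace $(v,w)$ by $(w,v)$.
- If exactly one line is neutral, replace $(v,w)$ by any pair of determinant $1$ that contains the neutral line, in either position.

In the second case the other line of the new pair is again non-neutral.

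## 4. Secondary Height

An open wall will allow us to descend. In this section we show that one can be reached by steps.

Let $A$ be a flat alcove with normalized basis. Its *plateau* $\Pi(A)$ is the closure of the union of those alcoves of its frame for which $a^+(v_i)=1$ for all $i$. The secondary height of $A$ is the number of alcoves in $\Pi(A)$.

**Lemma 4.1.** *The plateau is convex. It contains only finitely many alcoves if and only if $A$ has no integral face.*

*Proof.* Follow a generic segment from $\omega$ to $\omega'$. By (3.3), each crossing changes
$$\sum_i(\omega'_i-\omega_i)\log a^+(v_i)$$
by a positive multiple of $\log\delta^+\ge0$. If both ends lie in $\Pi(A)$, then $\delta^+=1$ at every crossing. This proves convexity.

It follows that $\Pi(A)$ is defined by inequalities of the form $\omega_i+k\ge\omega_j$. So it contains infinitely many alcoves exactly when it is stable under adding positive multiples of some $\mathbf 1_I$. In that direction each crossing multiplies $a_I^+$ by $\delta^+$. By Lemma 3.2 all these factors equal $1$ exactly when $m_I=1$. ∎

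**Proposition 4.2.** *From a flat alcove without integral faces, a sequence of steps through such alcoves leads to one with an open wall.*

*Proof.* Suppose not. Among the alcoves that can be reached choose $A$ of least secondary height. Put $\Pi=\Pi(A)$ and let $N$ be the height of $A$. We repeatedly use that $a^+$ is unaffected when a basis vector is modified by a term of greater weight.

*Walls inside the plateau.* Let $(v,w)$ be a wall of $A$ with $\delta^+=1$, so that $w$ is neutral. Suppose $v$ is not neutral. Then there is a step to an alcove $A'$ with wall $(w,v')$, where $v'=v+\rho w$ for some $\rho\in\mathbb Q$.

On the half-space where $w$ has greater weight than $v$, the two frames have the same numbers $a^+$. Since $v'$ is not neutral, convexity confines $\Pi(A')$ to this half-space. So $\Pi(A')$ is the part of $\Pi$ on the far side of the wall, contradicting minimality.

Thus both lines are neutral, and crossing the wall is a step. Repeating this, we see that every alcove of $\Pi$ is flat and can be reached.

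*Walls bounding the plateau.* At such a wall $(v,w)$ the line $w$ is not neutral. The wall is not open, so $v$ is neutral and there is a step to $(v,w+v)$. The new frame has the same numbers $a^+$ on the half-space containing $\Pi$, and $w+v$ is not neutral. So the new alcove has the same plateau, and all of the above applies to it.

Each bounding inequality $\omega_i+k\ge\omega_j$ of $\Pi$ therefore gives a substitution
$$v_j\mapsto v_j+t^kv_i. \tag{4.1}$$
Any sequence of these substitutions produces the normalized basis of a flat alcove of height $N$. Draw an arrow $i\to j$ for each of them. The resulting directed graph is strongly connected, since otherwise $\Pi$ would be stable under some $\mathbf 1_I$.

*Reduction modulo a prime.* The substitutions preserve $M'=\sum Rv_i$, which is not contained in $M$. Let $c$ be the least positive integer with $cM'\subseteq M$, and let $p$ be a prime dividing $c$. Multiplication by $c$ induces a map $M'/pM'\to M/pM$ of some rank $r$ with $0<r<n$. Its $r$-th exterior power has rank one. So there is a fixed non-zero $\zeta\in\bigwedge^r(M/pM)$ such that
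$$c^rv_I\equiv f_I\,\zeta \pmod p\qquad(|I|=r),$$
with $f_I\in\mathbb F_p[t,t^{-1}]$ not all zero.

Define the *width* of a non-zero Laurent polynomial as the difference between its highest and lowest exponents. If $f_I\ne0$, the face $I$ has $\nu\ge p^{\operatorname{width}f_I}$. By Lemma 2.3 it also has $\nu\le N$. So the widths stay bounded under all sequences of substitutions.

Fix $\omega$ in the interior of $\Pi$, and give a monomial $t^m$ of $f_I$ the *position* $m-\sum_{i\in I}\omega_i$. Since $r\in\{1,n-1\}$, substitution (4.1) changes exactly one $f_I$. It adds to it, up to sign, a copy of another $f_{I'}$ whose positions have been raised by $\omega_i+k-\omega_j>0$. The arrows $I'\to I$ again form a strongly connected graph.

A term of least position among all the $f_I$ is never altered. On the other hand, start at an $f_I$ containing a term of greatest position and apply the substitutions along a directed path. Each of them creates a term of strictly greater position, with increments bounded away from zero. Take a long path that ends at a polynomial containing a term of least position. That polynomial then has arbitrarily large width, a contradiction. ∎

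## 5. Extending Connections

From now on $n=3$. A *connection of height $N$* consists of:

- a set $\mathcal L(V)$ for every form of height at most $N$;
- a set $\mathcal L(C)$ for every chamber lying in such a form;
- a bijection $\mathcal L(V)\to\mathcal L(C)$ whenever $V$ contains $C$.

We require:

**(C)** If $C$ and $C'$ are adjacent, the *transport* $\mathcal L(C)\to\mathcal L(V)\to\mathcal L(C')$ is the same for all forms $V$ containing both.

This notion is self-dual. The whole section is devoted to the following statement.

**Proposition 5.1.** *For $N\ge2$, every connection of height $N-1$ extends to one of height $N$.*

Fix a connection of height $N-1$. A chamber or panel of a form of height at most $N$ is *old* if it occurs in a form of height less than $N$, and *new* otherwise. By Corollary 2.5, in a form of height $N$ "new" means "clean". Transports can be composed along paths of chambers. We call a hexagon *trivial* if the composite around it is the identity.

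We extend the connection first to panels, then to forms, and finally to the new chambers.

### Panels

To *trivialize* a panel is to identify the sets $\mathcal L(C)$ of its old chambers with a single set, in agreement with the transports already given. Old panels are trivialized. Lemma 1.3 implies:

**Observation 5.2.** *Let $(v,w,z)$ be a flat alcove of height $N$, and assume that $\Lambda_B^+\ne\Lambda_B^-$ for $B=\langle v,w\rangle$. If the panels of $\langle v,w,z\rangle$ at $B$ and at $z$ are trivialized, then the paths $\gamma_y$ for non-neutral $y\subset B$ all induce the same bijection between them.* ∎

Let $\sigma$ be a cusp of rank two, and let $e=(y,y')$ be a flat alcove for $M\cap\sigma$ without integral faces. A *lift* of $e$ is a flat alcove $(y,y',z)$ or $(ty',y,z)$ of which $\sigma$ is an integral face.

**Lemma 5.3.** *Let $A=(y,y',z)$ be a lift of $e$.*

1. *The wall $(y,y')$ has the same lattices in $A$ as in $e$. So every step of $e$ at this wall is a step of $A$ that keeps $z$.*
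2. *No face of $A$ other than $\sigma$ and $z$ is integral.*
3. *A step at the wall $(y',z)$ leads to a lift $(ty',y,z')$. If $z$ is not integral, neither is $z'$.*

*Proof.* The lattices of the wall in $A$ contain those in $e$. They have the same covolume because $\sigma$ is integral. This proves the first statement, and the second follows from Observation 3.3.

Crossing the wall $(y',z)$ multiplies $a^-(y)a^-(y')$ by $\delta^-$. Lemma 3.2 forces $\delta^-=1$, so $y'$ is neutral. Hence there is a step to $(y,z',y')=(ty',y,z')$. Either $z'=z$, or $z'$ is not neutral and therefore not in $M$. ∎

**Lemma 5.4.** *The panels of all forms of height $N$ can be trivialized in such a way that the transport between two adjacent old chambers does not depend on the panel.*

*Proof.* By duality it suffices to treat new panels at a cusp $\sigma$ of rank two.

*Transport along a flat alcove.* Let $A$ be a lift of $e=(y,y')$ of height $N$ in which $z$ is not integral. At each of the five faces other than $\sigma$, the two chambers of the hexagon lie in an old panel. Going around these five faces defines a bijection
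$$\tau_A\colon\mathcal L(y,\sigma)\to\mathcal L(y',\sigma).$$
We claim that it depends only on $e$.

The step in Lemma 5.3(3) does not change $\tau_A$, by Observation 5.2. So we may arrange that either wall of $e$ is a wall of $A$. We use induction on the number of steps that Proposition 4.2 requires for $e$.

If $e$ has an open wall, Lemma 1.3 joins $y$ to $y'$ by small pairs. Together with $z$ they give frames in forms of smaller height. So $\tau_A$ is the composite of the transports already given for these pairs, and does not depend on $A$.

Otherwise lift the first step $e\to e'$ to $A\to A'$. Either the frame is unchanged, or one non-neutral line is replaced by another. In the second case $\tau_A$ and $\tau_{A'}$ differ by the transport along a chain of small pairs, which depends only on the step $e\to e'$. The claim follows, and we write $\tau_e$ for $\tau_A$.

*Trivializing a panel.* Let $U$ be a new panel at $\sigma$ in a form $V$ of height $N$. We may assume $h(U)>1$, since otherwise it has no old chambers. Join two non-clean lines of $U$ if they have determinant at most $1$ in some order.

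This graph is connected. If $\Lambda^+(U)\ne\Lambda^-(U)$, use Lemma 1.3 and the fact that a neutral line has determinant $1$ with some non-neutral line. If the lattices are equal, use Observation 1.2: two clean lines cannot be adjacent in the Farey graph, as $h(U)>1$.

Each edge carries a transport, namely the given one for a small pair and $\tau_e$ for a pair $e$ of determinant $1$. To see that these are consistent, choose a complement $z$ of $\Lambda^-\cap U$ in $\Lambda^-$ that is not clean. One exists because the complements generate $\Lambda^-\not\subseteq M$. For an edge $(y,y')$, the alcove $(y,y',z)$ either has a vertex of smaller height or is a lift as above. So each transport is obtained by going along $\gamma_y$ to the old panel at $z$ and back along $\gamma_{y'}$. This trivializes $U$.

*Independence of the panel.* The panels containing two given chambers are the forms $\langle y,t^ky'\rangle$. We apply Observation 3.1. If one of them is old, the pair is small in each of them that is a new panel of a form of height $N$. If none is old, those occurring in forms of height $N$ are consecutive, and two consecutive ones both use the same $\tau_e$. ∎

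**Lemma 5.5.** *The hexagon of a flat alcove of height $N$ is trivial if all its chambers are old.*

*Proof.* By Observation 5.2, a step between two such alcoves does not affect triviality, and an alcove with an open wall has trivial hexagon. If there is no integral face, apply Proposition 4.2.

Otherwise we may assume by duality that a plane is integral. Its two lines are not integral, so the alcove is a lift of some $e$. Apply Proposition 4.2 to $e$ and lift the steps by Lemma 5.3. By part (2) of that lemma, all chambers met on the way are old. ∎

### Forms

Let $V$ be a form of height $N$. A vertex of $\Delta(V)$ is *isolated* if all its chambers are new. By Lemma 5.4 we have a set for every non-isolated vertex, and a bijection for every old chamber.

**Lemma 5.6.** *These data extend to a local system on $\Delta(V)$ with trivial holonomy.*

*Proof.* Call a frame *unimodular* if it is given by a basis of $\Lambda^+$. It suffices to make the hexagons of unimodular frames trivial. Indeed, $\Delta(V)$ becomes simply connected when all hexagons are filled in. If the primitive vectors of a frame span a proper sublattice of $\Lambda^+$, then $\Lambda^+$ contains a vector $w\neq0$ with coordinates in $[0,1)$. Observation 1.5 then reduces the index.

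*Frames without new chambers.* Apply Fact 1.1 to such a unimodular frame. In the first alternative, each frame obtained by substituting $w$ lies in a form of smaller height, by Lemma 2.2. So the hexagon is trivial by Observation 1.5. In the second alternative the reordered basis is a flat alcove, and Lemma 5.5 applies.

We record three facts about a basis $x,y,z$ of $\Lambda^+$, with $U=x+y$ the plane spanned by the first two vectors. Their duals hold as well.

(a) *If $x$, $y$ and $U$ are clean, then $U$ is isolated.* For then $h(U)=1$.

(b) *If $U$ is isolated, then $x$ and $y$ are not both isolated.* Otherwise the dual basis would lie in $M^*$.

(c) *Two opposite chambers of the hexagon are not both new.* Otherwise two basis vectors and the corresponding dual vectors would be global sections, and $E$ would be trivial.

*Chambers with exactly one isolated end.* Let $U$ be an isolated plane and let $z$ be a complement in $\Lambda^+$. If $y\subset U$ is a non-isolated line, then the plane $\langle y,z\rangle$ is not clean, by the dual of (a). So the path from $y$ through $\langle y,z\rangle$ to $z$ is old. These paths identify the sets at all such lines $y$ with each other.

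The identification does not depend on $z$. By (b) and Observation 1.2 it suffices to check this for two non-isolated lines given by a basis $y,y'$ of $\Lambda^+\cap U$. By symmetry it suffices to replace $z$ by the vector $z+y$. The difference is the hexagon of $\{z,z+y,y'\}$. None of its planes is clean, so it is trivial.

We assign the common set to $U$. This defines the bijections on the chambers $(y,U)$ with $y$ non-isolated. Isolated lines are treated dually. By construction, a unimodular hexagon is trivial if it has an isolated vertex whose two neighbours are not isolated.

*The other new chambers.* Let $(x,U)$ be a new chamber with both or neither of its ends isolated, and choose a basis $x,y,z$ adapted to it. The other five chambers of the hexagon already carry bijections. If neither end is isolated, they are old by (a) and (c). If both are isolated, then $y$ and $\langle x,z\rangle$ are not, by (b). So the two neighbouring chambers were treated above, and the remaining three are old.

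Define the bijection on $(x,U)$ so that this hexagon is trivial. Up to signs, any two adapted bases are related by the substitutions $y\mapsto y\pm x$ and $z\mapsto z\pm y$, which are dual to each other. For the first, the difference is the hexagon of $\{y,y\pm x,z\}$. If neither end is isolated, this hexagon has only old chambers, by (a) and (c). If both are isolated, it has the isolated vertex $U$ with non-isolated neighbours. In both cases it is trivial, so the definition does not depend on the basis.

Every unimodular hexagon is of one of the three kinds considered. ∎

Let $\mathcal L(V)$ be the set of global sections of this local system. It comes with bijections to $\mathcal L(C)$ for the old chambers $C$ of $V$. Condition (C) holds for pairs of old chambers.

### New Chambers

**Lemma 5.7.** *Two forms of height $N$ that are related by a move have an old chamber in common. All such chambers induce the same bijection between the two sets $\mathcal L$.*

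*Proof.* Write the forms as $V=U\oplus z$ and $U\oplus tz$ with $U$ a plane, so that $\det(U,z)=1$. We have to show that the old chambers on the paths $\gamma_y$ form a non-empty connected graph. If $U$ and $z$ are both clean, then $s_U\wedge s_z$ generates $\det E$, so $E=E_U\oplus\mathcal O$. Hence $U$ and $z$ are not both isolated, and the graph is non-empty.

An old middle chamber of $\gamma_y$ has a non-clean end, so it is adjacent to an old chamber at $U$ or at $z$. It remains to find a path $\gamma_y$ with three old chambers when neither $U$ nor $z$ is isolated.

If $z$ is not clean, take a non-clean $y$. One exists, because a plane all of whose lines are clean is clean, hence isolated. The case where $U$ is not clean is dual. If both are clean, again take a non-clean $y$. Then $\langle y,z\rangle$ is not clean either, since $E=E_U\oplus\mathcal O$. ∎

We obtain a local system on the graph of forms of height $N$ and moves between them. A loop whose forms share an old chamber has trivial holonomy. By Observation 3.3 this applies to the boundary of every flat alcove.

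**Lemma 5.8.** *Let $C$ be a new chamber. The graph of forms of height $N$ containing $C$ is connected and has trivial holonomy.*

*Proof.* Let $\sigma$ be either $C$ or a member of $C$ with $\nu(\sigma)=N$. Lemma 2.4 identifies the forms of height $N$ containing $\sigma$ with the forms of height $1$ for $\operatorname{gr}M\cong R^3$ that contain a standard flag. These are the forms $gV_0$ with $g\in\mathbf P(R)$, where $V_0=\mathbb Q^3$ and $\mathbf P$ is the stabilizer of the flag.

Consider the set of pairs $(g,\lambda)$ with $g\in\mathbf P(R)$ and $\lambda\in\mathcal L(gV_0)$. Let $\mathbf P(\mathbb Z)$ act by right multiplication on $g$. Let $d_i$ act by right multiplication on $g$ and transport of $\lambda$ along the move from $gV_0$ to $gd_iV_0$.

The product of the three $d_i$ in any order runs around an alcove, so it acts as $(g,\lambda)\mapsto(tg,\lambda)$. Thus the $d_i$ commute and their product is central. Moreover $d_k$ commutes with every element of $\mathbf P(\mathbb Z)$ that commutes with it as a matrix, since both products use the same move. So Lemma 1.6 applies.

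We first show that a loop of moves along one member of $C$ has trivial holonomy. By duality let this member be the line $x$. The forms on the loop share their panel at $x$, and we are done if that panel has an old chamber. Otherwise $\nu(x)=N$, and we take $\sigma=x$. The loop is traced by a word in $d_1,e_{12},e_{13}$ whose value stabilizes $V_0$. Since $e_{23},e_{32}\in\mathbf P(\mathbb Z)$, Lemma 1.6 shows that all $x_{12}(at^m)$ and $x_{13}(at^m)$ commute. So the action of such a word depends only on its value as a matrix, and the holonomy is trivial.

Now take $\sigma=C$. Every move between the forms under consideration comes from a splitting of $\mathbb Z^3$ compatible with the flag. So every path is traced by a word in $\mathbf P(\mathbb Z)$ and the $d_i$. These elements generate $\mathbf P(R)$, which gives connectedness.

The commutators $[x_{12}(at^m),x_{12}(bt^l)]$ trace loops of moves along the line of $C$. Written in terms of $d_3$, the corresponding commutators for $x_{23}$ trace loops of moves along its plane. So they act trivially. Together with Lemma 1.6, this gives all the relations of the group $\mathbf P(R)$ of upper triangular matrices. Hence the action factors through $\mathbf P(R)$, and the holonomy is trivial. ∎

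*Proof of Proposition 5.1.* For a new chamber $C$, let $\mathcal L(C)$ be the set of global sections over the graph in Lemma 5.8. It remains to check (C) when $C$ is new. By duality let $C=(y,\sigma)$ and $C'=(y',\sigma)$ share a cusp $\sigma$ of rank two.

Let $V$ and $V'$ be forms of height $N$ containing both chambers. Their panels at $\sigma$ are of the form $\langle y,t^ky'\rangle$, and have least height among these. By Observation 3.1 they are joined by moves of determinant $1$. Each such move extends to a move between forms of height $N$, by adding a complement in $\Lambda^-$.

Together with Lemma 2.6, this joins $V$ to $V'$ by moves through forms of height $N$ that contain both chambers. Transport along each move respects the bijections to $\mathcal L(C)$ and $\mathcal L(C')$. For a new chamber this holds by definition, and for an old one by Lemma 5.7. ∎

## 6. Proof of the Main Theorem

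Let $M=R^3$ and $\Gamma=\mathrm{GL}_3(R)$. Let $G$ be the group presented in the Main Theorem. The map $G\to\Gamma$ is surjective by Suslin's theorem $\mathrm{SL}_3(R)=\mathrm E_3(R)$ [Sus77, Corollary 7.10].

Let $V_0$ and $C_0$ be the standard form and chamber. Let $H\le G$ be generated by $\mathrm{GL}_3(\mathbb Z)$ and the central element $d_1d_2d_3$. Let $T\le G$ be generated by the upper triangular integral matrices and the $d_i$. Then $H$ maps isomorphically onto the stabilizer of $V_0$. By Lemma 1.6, $T$ maps isomorphically onto the stabilizer of $C_0$. The intersection $H\cap T$ maps onto the common stabilizer.

The forms of height $1$ and their chambers are the $\Gamma$-translates of $V_0$ and $C_0$. Define
$$\mathcal L(V)=\{gH\mid g\in G,\ gV_0=V\},\qquad\mathcal L(C)=\{gT\mid g\in G,\ gC_0=C\}.$$
If $V$ contains $C$, send $gH$ to $gT$, where the representative is chosen with $gC_0=C$. This is a well-defined bijection.

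**Lemma 6.1.** *This is a connection of height $1$.*

*Proof.* We check (C) for chambers sharing a plane; the other case is symmetric. Let $\mathrm{GL}_2(\mathbb Z)$ be the upper left block. Let $b\in T$, and let $\gamma,\gamma'\in\mathrm{GL}_2(\mathbb Z)$ not be upper triangular. We have to show that $b\gamma'C_0=\gamma C_0$ implies $b\gamma'T=\gamma T$ in $G$.

The subgroup of $T$ generated by the $x_{13}(at^m)$, the $x_{23}(at^m)$, $d_3$, $d_1d_2$ and $\operatorname{diag}(1,1,-1)$ is normalized by $T$ and by $\mathrm{GL}_2(\mathbb Z)$. So, up to diagonal signs, we may assume $b=x_{12}(f)d_1^k$ with $f\in R$. The first columns $(a,c)$ and $(a',c')$ of $\gamma$ and $\gamma'$ then satisfy
$$c'=\pm c\quad\text{and}\quad t^ka'+fc'=\pm a.$$

If $|c|>1$, then $a'$ is a unit modulo $c$. This forces $k=0$ and $f\in\mathbb Z$, so the relation takes place in $\mathrm{GL}_3(\mathbb Z)$.

If $|c|=1$, we may absorb triangular integral matrices and assume that $\gamma=\gamma'$ is the transposition $w$. Then $f=0$, and the relation is $d_1^kw=wd_2^k$. ∎

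*Proof of the Main Theorem.* By Proposition 5.1 this connection extends to all heights. The chambers common to the two ends of a move form a connected graph, so by (C) they all induce the same bijection. The three vertices of an alcove have a chamber in common. We therefore obtain a local system on $X$, and by Fact 1.4 its holonomy is trivial.

Since $d_i\in T$, transport along the move from $gV_0$ to $gd_iV_0$ sends $gH$ to $gd_iH$. Let $k$ lie in the kernel of $G\to\Gamma$. A word for $k$ traces a loop at $V_0$ whose holonomy sends $H$ to $kH$. Hence $k\in H$, and so $k=1$.

Thus $\Gamma=G$, which is finitely presented because $\mathrm{GL}_3(\mathbb Z)$ is. The subgroup $\mathrm{SL}_3(R)\times\langle d_1d_2d_3\rangle$ has finite index in $\Gamma$, so $\mathrm{SL}_3(R)$ is finitely presented as well. ∎

*Proof of the Corollary.* The symbols generate a central subgroup $S$ of $\mathrm{St}_3(R)$. They are bimultiplicative and satisfy $\{t,t\}=\{t,-1\}$. So $S$ is generated by $\{-1,-1\}$ and $\{t,-1\}$ and has order at most $4$. It maps onto $K_2(R)=K_2(\mathbb Z)\oplus K_1(\mathbb Z)$, which has order $4$.

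Form the group $(\mathrm{St}_3(R)/S)\rtimes R^\times$, where $u$ acts as conjugation by $\operatorname{diag}(u,1,1)$. By [Mil71, §§9–10] it contains copies of $\mathrm{GL}_3(\mathbb Z)$ and of the group of monomial matrices over $R$. These generate it and satisfy the relations of the Main Theorem. So it maps isomorphically onto $\Gamma$, and $K_2(3,R)=S$. ∎
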